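\documentclass[11pt]{amsart}
\usepackage{amssymb,booktabs}
\usepackage[centering,text={15.5cm,23cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{conventions}[theorem]{Conventions}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Conf}{\operatorname{Conf}}

\begin{document}

\title[Euler characteristics of branched projective structures]
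{A Harer--Zagier formula for branched projective structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the orbifold Euler characteristic of every stratum of branched
complex projective structures, in every genus. More generally, we treat moduli
spaces of second order Fuchsian equations with prescribed exponents and any
number of apparent singularities. The proof applies Serre duality twice under an
Euler integral, passing first to vector fields and then to branched covers of
the line. For one branch point the answer is a coefficient of the trace of a
product of $2\times2$ matrices. For logarithmic singularities it is a
quasi-polynomial in the exponents, and in the one-point case its value at zero
is the Harer--Zagier number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Harer and Zagier \cite{HZ} showed that the moduli space of pointed curves has
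orbifold Euler characteristic
\[
  \chi(\cM_{g,n})=(-1)^n\frac{(2g-3+n)!\,(2g-1)}{(2g)!}B_{2g},
  \qquad\text{so that}\quad \chi(\cM_{g,1})=\zeta(1-2g).
\]
The same question for curves carrying a geometric structure with cone points
took much longer. For translation surfaces, Costantini, M\"oller and Zachhuber
\cite{CMZ} expressed the answer by intersection numbers. Costantini, Giacchetto,
M\"oller, Sauvaget and Schmitt \cite{CGMSS} recently determined it for all
strata of $k$-differentials, with Hurwitz spaces as the case $k=0$.

Translation surfaces and branched covers of the line are both examples of
branched complex projective structures \cite{Man}. The holonomy of such
structures is well understood \cite{GKM,CDF,LF}, and their moduli spaces have
been constructed and stratified \cite{Bi,DFT}. The Euler characteristics of the
strata have remained unknown, and we are not aware of a conjectural formula. The
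strata are cut out by the nonlinear conditions that a differential equation have
no logarithmic solutions, and the topology of their fibers over $\cM_{g,n}$
jumps. The closest results concern one-dimensional families in genus one.
Eremenko, Gabrielov, Mondello and Panov \cite{EGMP} found the Euler
characteristics of the curves of Lam\'e functions. Chou, Wang and Wu \cite{CWW}
found the arithmetic genus of the curve of equations without logarithms on a
fixed pointed torus.

There are three natural questions.
\begin{enumerate}
\item[(A)] What is the Euler characteristic of an arbitrary stratum, possibly
with further regular singularities?
\item[(B)] Is there a closed form for one branch point, the higher genus
analogue of the Lam\'e equation?
\item[(C)] How does the answer depend on the cone angles?
\end{enumerate}
We answer (A) and (B) in full. We answer (C) for one branch point, and for any
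number of logarithmic points.

A projective connection on a curve is given locally by an equation
$\phi''=U\phi$. It has \emph{exponent} $\theta\in\CC$ at $z=0$ if
$U=(\theta^2-1)/4z^2+O(1/z)$. Suppose that the exponent is a positive integer
$a$. The point is \emph{logarithmic} if some local solution involves $\log z$,
and \emph{apparent} otherwise. An apparent point is a branch point of order
$a-1$, or cone angle $2\pi a$, of the associated projective structure.

Let $a\in\ZZ_{>0}^n$ and $\theta\in\CC^m$, with $n\geq1$ and $2g-2+n+m>0$.
Consider smooth projective curves of genus $g$ with distinct points
$p_1,\ldots,p_n,q_1,\ldots,q_m$, together with a projective connection that has
exponent $a_i$ at $p_i$, has exponent $\theta_j$ at $q_j$, and is holomorphic
elsewhere. Write $\cP_g(a;\theta)$ for the moduli stack of those for which all
$p_i$ are apparent, and $\cL_g(a;\theta)$ for the stack of those for which all
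$p_i$ are logarithmic. We omit $\theta$ if $m=0$. Thus the $\cP_g(a)$ are the
strata of branched projective structures, with labeled branch points.

Let $t_1,\ldots,t_m$ be variables with $t_j^2=0$, and let $w^c$, $c\in\CC$, be
symbols with $w^cw^{c'}=w^{c+c'}$. Put
\[
  T=1+\sum_jt_j,\qquad
  \Phi=w+w^{-1}+\sum_jt_j\bigl(w^{\theta_j}+w^{-\theta_j}\bigr),
\]
\begin{equation}\label{Eqn: rho}
  \rho(Y)=\exp\sum_{k\geq1}\frac{(2T)^k-[w^0]\Phi^k}{2k}\,Y^{-k}.
\end{equation}
Write Schur functions $s_\lambda$ as polynomials in the power sums $\pi_k$, let
$c(\square)$ be the content of a box, and define
\begin{equation}\label{Eqn: Z}
  Z=\sum_\lambda s_\lambda(\pi)\,s_\lambda(\tilde\pi)
    \prod_{\square\in\lambda}\rho\bigl(x+hc(\square)\bigr),
  \qquad \tilde\pi_k=\frac{x-T-Tx^{-k}}h.
\end{equation}
We expand in powers of $1/x$. This is a hypergeometric tau function in the sense
of \cite{OS}.

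\begin{maintheorem}\label{Thm: general}
With $d=a_1+\dots+a_n$, we have
\begin{equation}\label{Eqn: general}
  \chi\bigl(\cL_g(a;\theta)\bigr)
  =(-1)^{d+n}\,\bigl[t_1\cdots t_m\,h^{2g-2+n}x^{-d}\bigr]\,
  \frac{\partial^n\log Z}{\partial\pi_{a_1}\cdots\partial\pi_{a_n}}
  \bigg|_{\pi=0}.
\end{equation}
The Euler characteristic of every stratum with apparent singularities is then
\begin{equation}\label{Eqn: sieve}
  \chi\bigl(\cP_g(a;\theta)\bigr)=\chi(\cM_{g,n+m})
  +\sum_{\emptyset\neq I\subseteq\{1,\ldots,n\}}(-1)^{|I|}\,
  \chi\bigl(\cL_g(a_I;\theta,a_{I^c})\bigr).
\end{equation}
\end{maintheorem}

This is proved in \S\ref{SS: branch values}. No genericity is assumed. Resonances
among the exponents enter only through the constant terms $[w^0]\Phi^k$.

For $n=1$ the sum over partitions can be carried out. Put
\[
  A(Y)=\rho(Y)\begin{pmatrix}Y-T&-T\\1&-1\end{pmatrix}.
\]
On a closed surface, where $m=0$, we have $T=1$ and
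$\rho(Y)=\frac12\bigl(1+\sqrt{(Y+2)/(Y-2)}\bigr)$.

\begin{maintheorem}\label{Thm: trace}
For every integer $a\geq1$ and $2g-1+m>0$,
\[
  \chi\bigl(\cP_g(a;\theta)\bigr)=\chi(\cM_{g,m+1})
  -\frac1{a^2}\bigl[t_1\cdots t_m\,h^{2g}Y^{-1}\bigr]
  \tr\bigl(A(Y+ah)\cdots A(Y+2h)A(Y+h)\bigr).
\]
\end{maintheorem}

This follows from Lemmas~\ref{Lem: hooks} and~\ref{Lem: transfer}. For the last
statement, a \emph{quasi-polynomial} is a function given by a polynomial on each
coset of $2\ZZ^n$.

\begin{maintheorem}\label{Thm: polynomial}
For $2g-2+n>0$, the function $a\mapsto\chi(\cL_g(a))$ on $\ZZ_{>0}^n$ is a
quasi-polynomial. For $n=1$, its value at $a=0$ is $\zeta(1-2g)$. In particular,
for one branch point, $\chi(\cP_g(a))$ is a quasi-polynomial that vanishes at
$a=0$.
\end{maintheorem}

The two parts are Propositions~\ref{Prop: several} and~\ref{Prop: zero}. A point
of exponent zero always has a logarithmic solution, so the space that deserves
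the name $\cL_g(0)$ is an affine bundle over $\cM_{g,1}$. The extrapolation thus
returns the correct number, although neither \eqref{Eqn: general} nor its proof
makes sense at $a=0$. Norbury \cite{No} found the same phenomenon for lattice
point counts in $\cM_{g,n}$. We have not determined the value at zero for
$n\geq2$.
\medskip

In \S\ref{Sec: calculus} we set up integration against the Euler characteristic
\cite{Vi} with exponential weights. In this calculus, Serre duality becomes a
Poisson summation formula. This is an elementary version of motivic Poisson
summation \cite{HK,CL}, and it is the device known as dimensional reduction in
Donaldson--Thomas theory \cite{BBS}.

Section~\ref{Sec: vector fields} contains the main geometric step. The nonlinear
condition of being logarithmic has a very simple Fourier transform. As a result,
$\cL_g(a;\theta)$ can be replaced by a space of meromorphic vector fields, with
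a weighted sum of the multipliers at their zeros as potential.

In \S\ref{Sec: covers} we invert the vector field to get a differential,
linearize the potential by Gaussian integrals, and apply duality again. This
leads to decorated covers of $\PP^1$. We integrate over their branch values,
following the treatment of Hurwitz spaces by Cordes, Moore and Ramgoolam
\cite{CMR}.

The last two sections extract consequences. In \S\ref{Sec: trace} the trace
formula is obtained by finite differences. In \S\ref{Sec: polynomiality} we use a
formula of Bychkov, Dunin-Barkowski, Kazarian and Shadrin \cite{BDKS} to write
\eqref{Eqn: general} as a residue of a rational form.

\begin{conventions}
Stacks are Deligne--Mumford and of finite type over $\CC$. All Euler
characteristics are orbifold Euler characteristics, so a point with automorphism
group $G$ counts $1/|G|$. They depend only on the reduced structure. Square
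brackets denote coefficient extraction.
\end{conventions}


\section{Projective connections and Euler integrals}
\label{Sec: calculus}

\subsection{The moduli spaces}

Under a change of coordinate, the coefficient $U$ transforms by
$\tilde U=U\,(dz/d\tilde z)^2-\frac12\{z,\tilde z\}$, where $\{\,,\}$ is the
Schwarzian derivative. Hence the difference of two connections is a quadratic
differential. For a pointed curve $C$ with canonical bundle $K$, put
\[
  P=\sum_ip_i,\qquad Q=\sum_jq_j,\qquad B=\sum_i(a_i-1)p_i.
\]
Connections with the prescribed exponents form a torsor under the sheaf
$K^2(P+Q)$. Its $H^1$ vanishes because $2g-2+n+m>0$. The global connections thus
form an affine space $\cQ_C$, and these spaces form an affine bundle
$\cQ\to\cM_{g,n+m}$.

\begin{lemma}\label{Lem: Frobenius}
The equation with $U=(a^2-1)/4z^2+\sum_{j\geq1}c_jz^{j-2}$ is apparent at $0$ if
and only if $c_a=G_a(c_1,\ldots,c_{a-1})$. Here $G_a$ is a polynomial,
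homogeneous of degree $a$ for $\deg c_j=j$, with quadratic part
$\sum_{j=1}^{a-1}c_jc_{a-j}/(j(a-j))$.
\end{lemma}

\begin{proof}
The point is apparent if and only if there is a solution
$z^{(1-a)/2}\sum_{k\geq0}\phi_kz^k$ with $\phi_0=1$. The equation reads
$k(k-a)\phi_k=\sum_{j=1}^kc_j\phi_{k-j}$. For $0<k<a$ it gives $\phi_k$ as a
homogeneous polynomial of degree $k$ with linear part $-c_k/(k(a-k))$. The case
$k=a$ is the stated condition, and $k>a$ imposes none.
\end{proof}

So $\cP_g(a;\theta)$ is closed and $\cL_g(a;\theta)$ is open in $\cQ$. Since
$\chi(\cQ)=\chi(\cM_{g,n+m})$, inclusion--exclusion gives \eqref{Eqn: sieve}.

\subsection{Euler integrals with exponential weights}

Let $\Lambda$ be the $\QQ$-algebra with basis $w^c$, $c\in\CC$. For a regular
function $\varphi$ on a stack $X$, the number $\chi(\varphi^{-1}(c))$ takes one
value $\chi_{\mathrm{gen}}$ for all but finitely many $c$. Define
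\[
  \int_Xw^\varphi
  =\sum_{c\in\CC}\bigl(\chi(\varphi^{-1}(c))-\chi_{\mathrm{gen}}\bigr)w^c
  \in\Lambda.
\]
This is additive in $X$, and equals $\chi(X)w^c$ if $\varphi$ is the constant
$c$. An \emph{exponential function} on a stack $S$ is a $\QQ$-linear combination
of functions $b\mapsto\int_{X_b}w^\varphi$, for morphisms $X\to S$ with fibers
$X_b$. Its integral over $S$ is the same combination of the $\int_Xw^\varphi$.

\begin{lemma}\label{Lem: calculus}
\begin{enumerate}
\item The integral of an exponential function depends only on its values.
Exponential functions are closed under products, pullback and integration along
fibers. Fubini's theorem holds, and the integral of an external product is the
product of the integrals.
\item If $\ell$ is a nonconstant affine function on $\CC^N$, then
$\int_{\CC^N}w^\ell=0$. For $\kappa\neq0$,
\[
  \int_{y\in\CC}w^{\theta y-\kappa y^2}=-w^{\theta^2/4\kappa},\qquad
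  \int_{y\in\CC^*}w^{\kappa y}=-1.
\]
\item Let $\Xi$ be a formal power series without constant term whose
coefficients are exponential functions on a variety $S$. Write $\Conf_k(S)$ for
the space of $k$ distinct ordered points. Then
\[
  \sum_{k\geq0}\frac1{k!}\int_{\Conf_k(S)}\Xi(b_1)\cdots\Xi(b_k)
  =\exp\int_S\log(1+\Xi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A combination of fiber integrals vanishes at every $b$ exactly when the same
combination of the constructible functions
$(b,c)\mapsto\chi(X_b\cap\varphi^{-1}(c))$ is independent of $c$. This property
survives Euler integration over $b$, so the integral is well defined. The
function $c\mapsto\chi(\varphi^{-1}(c))$ attached to
$(X\times X',\varphi+\varphi')$ is the convolution of those of the factors.
Constant functions form an ideal for convolution, with quotient $\Lambda$. This
proves multiplicativity. The rest of (1) follows by taking fiber products and
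compositions.

For (2), all fibers of $\ell$ have Euler characteristic one. The fibers of a
quadratic polynomial have two points, except over the critical value. The last
integral is the one over $\CC$ minus the value at $y=0$.

For (3), M\"obius inversion writes the indicator function of $\Conf_k(S)$ as a
sum over set partitions of the indicator functions of diagonals. A block of size
$j$ has weight $(-1)^{j-1}(j-1)!$ and contributes $\int_S\Xi^j$. Now apply the
exponential formula.
\end{proof}

\begin{lemma}\label{Lem: duality}
Let $E$ be a line bundle on $C$, let $S$ be an effective divisor, and let
$\beta\in H^0(E(S)/E)$. Then
\[
  \chi\bigl\{s\in H^0(E(S))\bigm| s\mapsto\beta\bigr\}
  =\int_{\eta\in H^0(K\otimes E^{-1})}w^{\pm\sum_{r\in S}\Res_r\eta\beta}.
\]
\end{lemma}

\begin{proof}
By Serre duality, $\beta$ lifts if and only if the exponent vanishes identically
in $\eta$. In this case the lifts form an affine space and both sides are $1$.
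Otherwise both sides are $0$.
\end{proof}


\section{From logarithmic singularities to vector fields}
\label{Sec: vector fields}

\subsection{The local integral}

A nonzero meromorphic vector field $\xi$ determines a projective connection
$U_\xi$, whose charts are the primitives of the differential $1/\xi$. Writing
$\xi=\xi(z)\partial_z$, we have $U_\xi=(\sqrt\xi)''/\sqrt\xi$. At a point where
$\xi$ has order $e$,
\begin{equation}\label{Eqn: U xi}
  U_\xi=\frac{e(e-2)}{4z^2}+O(1/z).
\end{equation}

Fix an integer $a\geq1$. Let $J$ be the space of germs of connections of
exponent $a$, modulo quadratic differentials of order at least $a-1$. Any local
coordinate identifies $J$ with $\CC^a$ through $(c_1,\ldots,c_a)$. By
Lemma~\ref{Lem: Frobenius}, $J$ is the disjoint union of an apparent locus
$J^{\mathrm{app}}$ and a logarithmic locus $J^{\log}$. Fix $U_0\in J$.

\begin{lemma}\label{Lem: local}
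For a germ $\xi$ with $\ord\xi\geq1-a$,
\[
  \int_{U\in J^{\log}}w^{\Res\xi(U-U_0)}=
  \begin{cases}
    (-1)^a\,w^{\Res\xi(U_\xi-U_0)},&\ord\xi=1-a,\\
    0,&\ord\xi>1-a.
  \end{cases}
\]
\end{lemma}

\begin{proof}
If $\ord\xi>1-a$, the integrand does not depend on $c_a$. The fibers of
$J^{\log}$ over $(c_1,\ldots,c_{a-1})$ are copies of $\CC^*$, so the integral
vanishes.

If $\ord\xi=1-a$, choose the coordinate so that $1/\xi=z^{a-1}dz$. Then $U_\xi$
is the origin of $J$, and $\Res\xi(U-U_\xi)=c_a$. Since $\int_Jw^{c_a}=0$, it
remains to show that
\[
  \int_{J^{\mathrm{app}}}w^{c_a}=\int_{\CC^{a-1}}w^{G_a}=(-1)^{a-1}.
\]
Let $1\leq j<a/2$, and suppose that the integral has been reduced to the
coordinate subspace with variables $c_j,\ldots,c_{a-j}$. By homogeneity, the only
monomial there that contains $c_{a-j}$ is $c_jc_{a-j}$. Its coefficient is
nonzero by Lemma~\ref{Lem: Frobenius}. Integration over $c_{a-j}$ therefore sets
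$c_j=0$ and removes both variables. If $a$ is odd, this process ends at a point,
with value $1$. If $a$ is even, it ends with the function $4c_{a/2}^2/a^2$ on a
line, with value $-1$.
\end{proof}

\subsection{The first duality}

Fix a pointed curve $C$, and let $\cL_C\subset\cQ_C$ be the fiber of
$\cL_g(a;\theta)$. Let
\[
  \cV_C\subset H^0\bigl(K^{-1}(B-Q)\bigr)
\]
be the open set of vector fields of order exactly $1-a_i$ at every $p_i$. For a
point $r\notin P$, put $\theta_r=\theta_j$ if $r=q_j$, and $\theta_r=1$
otherwise.

\begin{proposition}\label{Prop: first}
The function $W(\xi)=\frac14\sum_{\xi(r)=0}\theta_r^2\,\xi'(r)$ is regular on
$\cV_C$, and
\[
  \chi(\cL_C)=(-1)^d\int_{\cV_C}w^W.
\]
\end{proposition}

\begin{proof}
Choose $U_0\in\cQ_C$, and let $J_i$ be the space $J$ at $p_i$. Apply
Lemma~\ref{Lem: duality} with $E=K^2(Q-B)$ and $S=\sum a_ip_i$ to the fibers of
$\cQ_C\to\prod J_i$. This gives
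\[
  \chi(\cL_C)=\int_{(U_i)\in\prod J_i^{\log}}\
  \int_{\xi\in H^0(K^{-1}(B-Q))}w^{\sum_i\Res_{p_i}\xi(U_i-U_0)}.
\]
Integrate over the $U_i$ first. By Lemma~\ref{Lem: local}, the result is
$(-1)^d\int_{\cV_C}w^{W'}$, where $W'=\sum_i\Res_{p_i}\xi(U_\xi-U_0)$. This
function is regular on $\cV_C$.

The product $\xi(U_\xi-U_0)$ is a global meromorphic differential. Away from
$P$, its poles are among the zeros of $\xi$, which include the $q_j$. By
\eqref{Eqn: U xi} it is holomorphic at a multiple zero. At a simple zero $r$ its
residue is
\[
  \xi'(r)\Bigl(-\frac14-\frac{\theta_r^2-1}4\Bigr)=-\frac14\theta_r^2\,\xi'(r).
\]
The residue theorem gives $W'=W$.
\end{proof}


\section{From vector fields to branched covers}
\label{Sec: covers}

\subsection{The second duality}

The zero divisor $D=\sum e_rr$ of a field $\xi\in\cV_C$ is disjoint from $P$,
contains $Q$, and has degree
\[
  \delta=d-(2g-2+n).
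\]
For any effective divisor $D$ with these three properties, let $D_1$ be its set
of simple points and $D_2$ its set of multiple points. Let $F_D$ be the variety
of pairs $(f,y)$, where $f$ is a rational function on $C$ with polar divisor
exactly $\sum a_ip_i$, where $y\in\CC^{D_1}$, and
\begin{equation}\label{Eqn: decoration}
  f(r)=y_r^2\quad(r\in D_1),\qquad \ord_rf=e_r-1\quad(r\in D_2).
\end{equation}
The $F_D$ form an algebraic family over each stratum of divisors with fixed
multiplicities.

\begin{proposition}\label{Prop: second}
We have
\[
  \chi(\cL_C)=(-1)^{d+n}\int_D(-1)^{|\supp D|}
  \int_{F_D}w^{\sum_{r\in D_1}\theta_ry_r}.
\]
\end{proposition}

\begin{proof}
We compute the integral of Proposition~\ref{Prop: first} over the fields with a
fixed zero divisor $D$. For $I\subseteq P\cup D_2$, regarded as a reduced
divisor, put $\Omega_I=H^0(K(D-B-I))$. The line bundle has degree $-|I|$. Hence
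$\Omega_I=0$ for $I\neq\emptyset$, and $\omega=1/\xi$ identifies our fields with
$\Omega_\emptyset\setminus\{0\}$. Since $P$ is nonempty, the indicator function
of this set is $\sum_I(-1)^{|I|}1_{\Omega_I}$.

At $r\in D_1$ we have $\Res_r\omega=1/\xi'(r)$, while the points of $D_2$ do not
contribute to $W$. The Gaussian integral of Lemma~\ref{Lem: calculus}(2) gives
\[
  w^W=(-1)^{|D_1|}\int_{y\in\CC^{D_1}}
  w^{\sum\theta_ry_r-\sum y_r^2\Res_r\omega}.
\]
The exponent is now affine in $\omega$. By Lemma~\ref{Lem: duality} with
$E=\mathcal O(B+I-D)$ and $S=D_1$,
\[
  \int_{\omega\in\Omega_I}w^{-\sum y_r^2\Res_r\omega}
  =\chi\bigl\{f\in H^0(\mathcal O(B+I-D+D_1))\bigm|
  f(r)=y_r^2\text{ for }r\in D_1\bigr\}.
\]
Adding a point to $I$ lowers the permitted order of $f$ there by one. In the
alternating sum over $I$, only those $f$ survive that attain the lowered order at
every point of $P\cup D_2$. These orders are $-a_i$ and $e_r-1$, and the sign is
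$(-1)^{n+|D_2|}$. Integrating over $y$ and $D$ proves the formula.
\end{proof}

\subsection{Integration over the branch values}
\label{SS: branch values}

A \emph{decorated cover} is a finite map $f\colon C\to\PP^1$ from a smooth
projective curve, not necessarily connected, with the following data. The first
is an effective divisor $D$ disjoint from the poles, together with
$y\in\CC^{D_1}$, subject to \eqref{Eqn: decoration}. The second is a collection
of distinct points $q_j\in\supp D$, indexed by a subset $N$ of
$\{1,\ldots,m\}$. If the poles have orders $a_1,\ldots,a_n$, give the cover the
weight
\[
  \hbar^{-\chi(f^{-1}(\CC))}\,u^{\deg D}\,(-1)^{|\supp D|}\,
  w^{\sum\theta_ry_r}\prod_{j\in N}t_j\prod_i\pi_{a_i}.
\]
Let $Z^{\mathrm{cov}}$ be the integral of this weight over all decorated covers.
The coefficient of each monomial in $\hbar,u,t,\pi$ is an integral over a stack
of finite type. By multiplicativity and $t_j^2=0$, the series
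$\log Z^{\mathrm{cov}}$ is the integral over connected covers. Differentiating in
the $\pi_{a_i}$ labels the poles. Integrating Proposition~\ref{Prop: second} over
$\cM_{g,n+m}$ therefore gives
\begin{equation}\label{Eqn: covers}
  \chi\bigl(\cL_g(a;\theta)\bigr)=(-1)^{d+n}
  \bigl[t_1\cdots t_m\,\hbar^{2g-2+n}u^\delta\bigr]\,
  \partial_{\pi_{a_1}}\cdots\partial_{\pi_{a_n}}\log Z^{\mathrm{cov}}
  \big|_{\pi=0}.
\end{equation}

\begin{proposition}\label{Prop: tau}
The substitution $u=1/x$, $\hbar=h/x$ turns $Z^{\mathrm{cov}}$ into $Z$.
\end{proposition}

\begin{proof}
Fix the degree $d$. Call $b\in\CC^*$ \emph{special} if it is a branch value or
lies in $f(D)$. We first sum over the decorations of a single point of $C$. A
point over $b\in\CC^*$ is either absent from $D$ or a simple point of $D$. It
contributes
\[
  1-u\Phi_b,\qquad
  \Phi_b=\sum_{y^2=b}\Bigl(w^y+\sum_jt_jw^{\theta_jy}\Bigr).
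\]
A zero of $f$ of order $k$ has multiplicity $0$, $1$ or $k+1$ in $D$. It
contributes $1-uT-u^{k+1}T$, which equals $\hbar\tilde\pi_k$ after the
substitution.

Covers unramified outside $0,b_1,\ldots,b_k,\infty$ correspond to tuples
$(\sigma_0,\sigma_1,\ldots,\sigma_k,\sigma_\infty)$ in $S_d$ with product one,
each counted with weight $1/d!$. If $\ell(\sigma)$ is the number of cycles, then
\[
  -\chi\bigl(f^{-1}(\CC)\bigr)
  =\sum_{i=1}^k\bigl(d-\ell(\sigma_i)\bigr)-\ell(\sigma_0).
\]
Let $\pi_\sigma$ be the product of the $\pi_j$ over the cycle lengths of
$\sigma$, and define $\tilde\pi_\sigma$ likewise. Consider the central elements
\[
  \Pi=\sum_\sigma\pi_\sigma\,\sigma,\qquad
  \tilde\Pi=\sum_\sigma\tilde\pi_\sigma\,\sigma,\qquad
  \Omega(b)=\sum_\sigma\hbar^{d-\ell(\sigma)}(1-u\Phi_b)^{\ell(\sigma)}\sigma
\]
of the group algebra of $S_d$. The decorated covers whose special values are
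exactly $b_1,\ldots,b_k$ have total weight
\[
  \frac1{d!}\,[\mathrm{id}]\ \Pi\,\tilde\Pi\prod_{i=1}^k\bigl(\Omega(b_i)-1\bigr)
  =\sum_{\lambda\vdash d}s_\lambda(\pi)s_\lambda(\tilde\pi)
  \prod_{i=1}^k\bigl(\Omega_\lambda(b_i)-1\bigr).
\]
Here we used the Frobenius character formula, and $\Omega_\lambda(b)$ is the
scalar by which $\Omega(b)$ acts on the irreducible representation $\lambda$. By
the content formula of Jucys \cite{Ju},
\[
  \Omega_\lambda(b)=\prod_{\square\in\lambda}
  \bigl(1-u\Phi_b+\hbar c(\square)\bigr).
\]
Now integrate over $\Conf_k(\CC^*)$, divide by $k!$ and sum over $k$. By
Lemma~\ref{Lem: calculus}(3) and $\chi(\CC^*)=0$, a box of content $c$
contributes
\[
  \exp\int_{\CC^*}\log(1+\hbar c-u\Phi_b)
  =\exp\Bigl(-\sum_{k\geq1}\frac{(x+hc)^{-k}}k\int_{\CC^*}\Phi_b^k\Bigr).
\]
Pull back along the double cover $b=y^2$. A monomial $w^\kappa$ of $\Phi^k$
becomes $w^{\kappa y}$. Its integral over $\CC^*$ is $-1$ if $\kappa\neq0$ and
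$0$ if $\kappa=0$. The coefficients of $\Phi^k$ sum to $(2T)^k$, so
\[
  \int_{\CC^*}\Phi_b^k=-\tfrac12\bigl((2T)^k-[w^0]\Phi^k\bigr).
\]
The contribution of the box is therefore $\rho(x+hc)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: general}]
The substitution is injective on monomials and sends $\hbar^{2g-2+n}u^\delta$ to
$h^{2g-2+n}x^{-d}$. Thus \eqref{Eqn: covers} becomes \eqref{Eqn: general}.
Formula \eqref{Eqn: sieve} was noted after Lemma~\ref{Lem: Frobenius}.
\end{proof}

For $m=0$, put $Y=v+1/v$ with $v$ small. Then
$1-\Phi/Y=(1-vw)(1-v/w)/(1+v^2)$ and $1-2/Y=(1-v)^2/(1+v^2)$. Taking logarithms
and inserting them in \eqref{Eqn: rho} gives
\begin{equation}\label{Eqn: rho closed}
  \rho=\frac1{1-v}=\frac12\Bigl(1+\sqrt{\frac{Y+2}{Y-2}}\Bigr).
\end{equation}


\section{One branch point and the trace formula}
\label{Sec: trace}

In this section $n=1$ and $m$ is arbitrary. Put $\nu=T/h$ and $z_j=Y+jh-T$, let
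$R(Y)=\prod_{j=1}^a\rho(Y+jh)$, and define the polynomial
\[
  \Sigma=\sum_{i+j\leq a-1}\binom\nu i\binom{-\nu}j\,z_{j+1}\cdots z_{a-i}
  -T\sum_{i+j\leq a-2}\binom{\nu-1}i\binom{-\nu-1}j\,z_{j+2}\cdots z_{a-1-i}.
\]

\begin{lemma}\label{Lem: hooks}
We have
$a^2h\,[x^{-a}]\,\partial_{\pi_a}\log Z|_{\pi=0}=(-1)^{a-1}[Y^{-1}]\,R\,\Sigma-aT$.
\end{lemma}

\begin{proof}
Only hooks $(i|j)$ with arm $i$, leg $j$ and $i+j=a-1$ contribute. Let $s_{ij}$
be the Schur function of this hook at the power sums $x^k\tilde\pi_k$. By
homogeneity,
\begin{equation}\label{Eqn: hook sum}
  a\,[x^{-a}]\,\partial_{\pi_a}\log Z\big|_{\pi=0}
  =\sum_{i+j=a-1}[x^{-1}]\,\frac{(-1)^js_{ij}}x\,R\bigl(x-(j+1)h\bigr).
\end{equation}
With $N=(x-T)/h$, the complete symmetric functions of this specialization have
generating series $H(\alpha)=(1-x\alpha)^{-N}(1-\alpha)^\nu$. The hook identity
\cite[\S I.3]{Mac} reads
\[
  \sum_{i,j\geq0}(-1)^js_{ij}\,\alpha^i\beta^j
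  =\frac{H(\alpha)/H(\beta)-1}{\alpha-\beta}.
\]
Apply $1+\alpha\partial_\alpha+\beta\partial_\beta$ to both sides. For $i+j=a-1$
this shows that $ah(-1)^js_{ij}/x$ is the coefficient of $\alpha^i\beta^j$ in
\begin{equation}\label{Eqn: two terms}
  (x-T)\frac{(1-x\beta)^{N-1}}{(1-x\alpha)^{N+1}}\cdot
  \frac{(1-\alpha)^\nu}{(1-\beta)^\nu}
  \ -\ T\,\frac{(1-x\beta)^N}{x(1-x\alpha)^N}\cdot
  \frac{(1-\alpha)^{\nu-1}}{(1-\beta)^{\nu+1}}.
\end{equation}

The residue $[x^{-1}]$ is invariant under translation. So in each summand of
\eqref{Eqn: hook sum} we may take the argument of $R$ as the new variable $Y$.
Change notation, and let $\alpha^i\beta^j$ be the monomial taken from the factor
of \eqref{Eqn: two terms} that is free of $x$. The other factor supplies
$\alpha^{k-l}\beta^l$, where $k=a-1-i-j$ and $0\leq l\leq k$. Then
$x=Y+(j+l+1)h$ and $hN=z_{j+l+1}$. The factors involving $x$ in the two terms
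contribute
\[
  \frac{(-1)^l\,x^k}{l!\,(k-l)!\,h^k}\,z_{j+1}\cdots z_{a-i}
  \qquad\text{and}\qquad
  \frac{(-1)^l\,x^{k-1}(x-T)}{l!\,(k-l)!\,h^k}\,z_{j+2}\cdots z_{a-1-i},
\]
the second for $k\geq1$. In both cases the sum over $l$ is a $k$-th finite
difference of a monic polynomial of degree $k$, and it replaces the fraction by
$(-1)^k$. The factors free of $x$ contribute $(-1)^{i+j}$ times the binomial
coefficients in $\Sigma$. Together these terms give $(-1)^{a-1}\Sigma$.

There remains the second term with $k=0$. It is $-T/Y+O(Y^{-2})$ times
$[\alpha^{a-1}](1-\alpha)^{-2}=a$. Since $R=1+O(1/Y)$, it contributes $-aT$.
\end{proof}

\begin{lemma}\label{Lem: transfer}
Let $M(z)=\left(\begin{smallmatrix}z&-T\\1&-1\end{smallmatrix}\right)$ and
$\mathbf M=M(z_a)\cdots M(z_1)$. Then $\Sigma=\tr\mathbf M-(-1)^a$.
\end{lemma}

\begin{proof}
Put $\gamma_i(z)=\prod_{l=0}^{i-1}(z-lh)^{-1}$, and define series in $1/z$ by
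\[
  F_h=\sum_{i\geq0}\binom{T/h}i\gamma_i,\qquad
  \tilde F_h=\sum_{i\geq0}\binom{T/h-1}i\gamma_{i+1}.
\]
Form the column vector $\mathbf r=(F_h,\tilde F_h)^t$ and the row vector
$\mathbf l=(F_{-h},-T\tilde F_{-h})$. We have
$z\gamma_{i+1}(z)=\gamma_i(z-h)$ and
$\gamma_i(z-h)-\gamma_i(z)=ih\gamma_{i+1}(z)$. With Pascal's rule, these give
\[
  M(z)\,\mathbf r(z-h)=z\,\mathbf r(z),\qquad
  \mathbf l(z+h)\,M(z)=z\,\mathbf l(z).
\]
The second identity is the first with $h$ replaced by $-h$. It follows that
$\mathbf l(z+h)\mathbf r(z)$ is an $h$-periodic series in $1/z$, so it equals its
constant term $1$.

Multiply the identity
$(\tr\mathbf M)\,\mathrm{Id}=\mathbf M+(\det\mathbf M)\mathbf M^{-1}$ by
$\mathbf l(z_1)$ on the left and by $\mathbf r(z_0)$ on the right. We obtain
\[
  \tr\mathbf M=z_1\cdots z_a\,\mathbf l(z_1)\mathbf r(z_a)
  +\frac{\det\mathbf M}{z_1\cdots z_a}\,\mathbf l(z_{a+1})\mathbf r(z_0).
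\]
Now take polynomial parts in $Y$. Since $\det M(z)=T-z$, the last term is
$(-1)^a+O(1/Y)$. The first term has polynomial part
$\Sigma+\sum_{i+j=a}\binom\nu i\binom{-\nu}j$, and the last sum is
$\binom0a=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: trace}]
By \eqref{Eqn: general} and the two lemmas, $a^2\chi(\cL_g(a;\theta))$ is the
coefficient of $t_1\cdots t_mh^{2g}$ in
\[
  [Y^{-1}]\,R\tr\mathbf M+(-1)^a\bigl(aT-[Y^{-1}]R\bigr).
\]
The last bracket is $\frac a2[w^0]\Phi$. It is independent of $h$ and linear in
the $t_j$, so it does not contribute when $2g-1+m>0$. Finally,
$R\,\mathbf M=A(Y+ah)\cdots A(Y+h)$, and \eqref{Eqn: sieve} gives the theorem.
\end{proof}


\section{Quasi-polynomiality and the value at zero}
\label{Sec: polynomiality}

From now on $m=0$. Put $\psi=\log\rho$ and
$\cS(u)=(e^{u/2}-e^{-u/2})/u$, and let
\[
  R_a(Y)=\prod_{j=1}^a\rho\Bigl(Y+\bigl(j-\tfrac{a+1}2\bigr)h\Bigr)
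  =\exp\Bigl(a\,\frac{\cS(ah\partial_Y)}{\cS(h\partial_Y)}\psi\Bigr).
\]

\subsection{The limit \texorpdfstring{$x\to\infty$}{at infinity}}

Replacing $\tilde\pi_k$ by $x^k\tilde\pi_k$ turns $Z$ into a series $Z'$, and
turns $[x^{-d}]$ in \eqref{Eqn: general} into $[x^0]$. Put
\[
  Y_x(z)=x+h\sum_{k\geq1}x^k\tilde\pi_kz^k
  =1+\frac{x-1}{1-xz}-\frac z{1-z}.
\]
With $\nabla_i=z_i\partial_{z_i}$, define
\[
  \Gamma=\sum_G\prod_{\{i,j\}\in E(G)}\biggl(\exp\Bigl(h^2u_iu_j\,
  \cS(hu_i\nabla_i)\cS(hu_j\nabla_j)\frac{z_iz_j}{(z_i-z_j)^2}\Bigr)-1\biggr),
\]
where $G$ runs over the connected simple graphs on $\{1,\ldots,n\}$. We use the
formula of \cite[Prop.\,3.6]{BDKS} for the derivatives of a hypergeometric tau
function. For $Z'$ and real $x>2$, it states that
\begin{equation}\label{Eqn: BDKS}
  a_1\cdots a_n\,\partial_{\pi_{a_1}}\cdots\partial_{\pi_{a_n}}\log Z'
  \big|_{\pi=0}
  =[z_1^{a_1}\cdots z_n^{a_n}]\ \Gamma\prod_{i=1}^n
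  \frac{e^{u_i(\cS(hu_i\nabla_i)-1)Y_x(z_i)}}{hu_i\,\cS(hu_i)}.
\end{equation}
Here one expands in $h$, replaces each $u_i^k$ by the derivative
$R_{a_i}^{(k)}(Y_x(z_i))$, and expands in the region
$|z_1|\ll\dots\ll|z_n|\ll1$. We have absorbed the factors $e^{u_i(Y_x(z_i)-x)}$
of \cite{BDKS} by Taylor's formula. The normalization $\rho(x)=1$ made there
only rescales both sides by $\rho(x)^d$.

If $n\geq2$, then $\Gamma$ is divisible by every $u_i$, so only $k\geq0$ occurs.
If $n=1$, there is the single further term $1/hu$, which calls for a primitive
of $R_a$. In genus $g\geq1$ only $[h^{2g}]R_a=O(Y^{-3})$ enters this term. Its
primitive is holomorphic at $Y=\infty$, and the constant of integration does not
affect $[z^a]$.

\begin{lemma}\label{Lem: limit}
The number $(-1)^{d+n}a_1\cdots a_n\,\chi(\cL_g(a))$ is the coefficient of
$h^{2g-2+n}$ on the right of \eqref{Eqn: BDKS}, with $Y_x$ replaced by
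\[
  Y(z)=1-\frac1z-\frac z{1-z}.
\]
\end{lemma}

\begin{proof}
The coefficient of $h^{2g-2+n}$ on the left is a convergent Laurent series in
$1/x$. If it has a limit as $x\to\infty$, this limit is its constant term.

On the right we have a finite sum. Each term is a rational function of degree
zero in the $z_i$, independent of $x$, times one factor for each variable of the
form
\begin{equation}\label{Eqn: factor}
  \kappa^{(k)}\bigl(Y_x(z)\bigr)\prod_l\nabla^{2j_l}Y_x(z),
  \qquad j_l\geq1,\qquad \sum_l(2j_l+1)\leq k+1.
\end{equation}
Here $\kappa$ is a coefficient of some $R_{a_i}$ in $h$. It is holomorphic for
$|Y|>2$, including $Y=\infty$.

For $x\geq100$ and $|z|\leq1/10$ we have $|Y_x(z)|>2$, and the only pole of $Y_x$
in this disk is a simple one at $z=1/x$. There the product in
\eqref{Eqn: factor} has a pole of order at most $\sum(2j_l+1)$. If the product is
nonempty, then $k\geq2$ and $\kappa^{(k)}(Y_x)$ vanishes to order at least $k+1$.
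So \eqref{Eqn: factor} is holomorphic on the disk. On the boundary circle it
converges uniformly to the same expression with $Y$ in place of $Y_x$. Hence its
Taylor coefficients converge. Only finitely many of them enter
\eqref{Eqn: BDKS}.
\end{proof}

Now substitute $z=v/(v-1)$. Then $Y(z)=v+1/v$, so \eqref{Eqn: rho closed}
applies, and
\[
  z^{-a}\rho^a=(-v)^{-a},\qquad \frac{dz}z=\frac{dv}{v(1-v)},\qquad
  \psi'=-\frac{v^2}{(1-v)(1-v^2)}.
\]
For $j\geq1$, the derivative $\psi^{(j)}$ with respect to $Y$ is a rational
function of $v$ with poles only at $\pm1$. It satisfies
\begin{equation}\label{Eqn: psi}
  \psi^{(j)}=O(Y^{-j-1})\ \text{ at }v=0,\qquad
  \psi^{(j)}=(-1)^j(j-1)!\,Y^{-j}+O(Y^{-j-1})\ \text{ at }v=\infty.
\end{equation}
For $k\geq0$, each coefficient of $\rho^{-a}R_a^{(k)}$ in $h$ is thus a
polynomial in $a$ whose coefficients are rational in $v$ and $O(Y^{-k})$ at
$v=\infty$. For $k\geq1$ it is divisible by $a$.

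\subsection{Quasi-polynomiality}

Call $\eta$ \emph{admissible} if it is a polynomial in $a_1,\ldots,a_n$ whose
coefficients are rational $n$-forms on $(\PP^1)^n$ of the following kind. Their
poles lie on the divisors $v_i\in\{0,\pm1,\infty\}$ and $v_i=v_j$, and are at
most simple along $v_i=\infty$. Write $v^{-a}=\prod v_i^{-a_i}$, and let $\Res$
be the iterated residue at $v_1=0,\ldots,v_n=0$, in this order.

\begin{lemma}\label{Lem: residue}
If $\eta$ is admissible, then $\Res v^{-a}\eta$ is a quasi-polynomial on
$\ZZ_{>0}^n$.
\end{lemma}

\begin{proof}
The form $v^{-a}\eta$ has no pole along any divisor $v_i=\infty$. This remains
true after taking the residue at $v_1=0$. By the residue theorem, that residue
is minus the sum of the residues at $v_1=\pm1$ and $v_1=v_j$. The orders of these
poles are bounded independently of $a$. So each residue is a finite sum of fixed
rational forms times polynomials in $a$, with $v_1^{-a_1}$ replaced by
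$(\pm1)^{a_1}$ or $v_j^{-a_1}$. The poles still lie on the listed divisors.
Repeat the argument for $v_2,\ldots,v_n$.
\end{proof}

\begin{proposition}\label{Prop: several}
For $n\geq2$, the function $\chi(\cL_g(a))$ is a quasi-polynomial on
$\ZZ_{>0}^n$.
\end{proposition}

\begin{proof}
Lemma~\ref{Lem: limit} and the substitution give
$a_1\cdots a_n\,\chi(\cL_g(a))=(-1)^n\Res v^{-a}\eta$, with $\eta$ polynomial in
$a$. The divisor $v_i=\infty$ is $z_i=1$, where $Y$ has a simple pole. Since
$u_i$ divides $\Gamma$, the coefficient of $u_i^k$ has a pole of order at most
$k$ there. This pole is canceled by $\rho^{-a_i}R_{a_i}^{(k)}$. So every term of
$\eta$ is regular along $v_i=\infty$, and $\eta$ is admissible.

It remains to divide by each $a_i$. At $a_i=0$ we have $R_0=1$, so only the
coefficient of $u_i^0$ survives. It comes from graphs in which $i$ is a leaf,
attached to some $j$. Such a term depends on $z_i$ only through the exact forms
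\[
  \nabla_j^l\,\frac{z_j\,dz_i}{(z_i-z_j)^2}
  =d_{z_i}\Bigl(\nabla_j^l\,\frac{z_i}{z_j-z_i}\Bigr).
\]
Thus $\eta=a_i\eta'+d_{v_i}\beta$, where $\eta'$ and $\beta$ are regular along
all the divisors at infinity. Integration by parts gives
\[
  \Res v^{-a}\eta
  =a_i\Res v^{-a}\Bigl(\eta'+\frac{dv_i}{v_i}\wedge\beta\Bigr),
\]
and the last form is admissible. By Lemma~\ref{Lem: residue}, on each coset of
$2\ZZ^n$ the function $\Res v^{-a}\eta$ is a polynomial divisible by every $a_i$.
It is therefore divisible by their product.
\end{proof}

\subsection{The constant term}

\begin{proposition}\label{Prop: zero}
For $n=1$ and $g\geq1$, the function $\chi(\cL_g(a))$ is a quasi-polynomial on
$\ZZ_{>0}$. Its value at $a=0$ is $\zeta(1-2g)$.
\end{proposition}

\begin{proof}
Write
\[
  \frac{e^{u(\cS(hu\nabla)-1)Y(z)}}{u\,\cS(hu)}
  =\frac1u+\sum_{k\geq1}C_k(z,h)\,u^k.
\]
We first treat the term $1/u$. We have
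$\rho^{-a}[h^{2g}]R_a=a\,b_g\psi^{(2g)}+a^2\kappa_a$, where $b_g\in\QQ$ and
$\kappa_a$ is polynomial in $a$. By \eqref{Eqn: psi}, $\kappa_a=O(Y^{-2})$ at
both $v=0$ and $v=\infty$. After two integrations by parts, the contribution of
this term to $\chi(\cL_g(a))$ is
\[
  -\frac1{a^2}\Res v^{-a}\bigl(a\,b_g\psi^{(2g)}+a^2\kappa_a\bigr)dY
  =-\Res v^{-a}\eta'_a,\qquad
  \eta'_a=b_g\psi^{(2g-1)}\frac{dv}v+\kappa_a\,dY.
\]
The form $\eta'_a$ is regular at $0$ and $\infty$. Lemma~\ref{Lem: limit} now
reads
\begin{equation}\label{Eqn: one point residue}
  \chi(\cL_g(a))=-\Res_{v=0}v^{-a}\eta_a,\qquad
  \eta_a=\eta'_a+[h^{2g}]\sum_{k\geq1}C_k\,
  \frac{\rho^{-a}R_a^{(k)}}a\,\frac{dz}z.
\end{equation}
Since $C_k$ has a pole of order at most $k+1$ at $z=1$, the form $\eta_a$ is
admissible. Hence, for $a\geq1$, $\chi(\cL_g(a))$ is the quasi-polynomial
$(\Res_{v=1}+\Res_{v=-1})\,v^{-a}\eta_a$. Its value at $a=0$ is
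$-(\Res_{v=0}+\Res_{v=\infty})\,\eta_0$.

At $a=0$ the fraction in \eqref{Eqn: one point residue} equals
$\cS(h\partial_Y)^{-1}\psi^{(k)}$. At $z=0$ every $\nabla^jY$ has a simple pole,
so $C_k$ has a pole of order at most $(k+1)/3$. By \eqref{Eqn: psi}, $\eta_0$ is
regular there.

At $v=\infty$ put $z=e^\epsilon$, so that $Y=1/\epsilon+O(1)$ and
$\nabla=\partial_\epsilon$. Then
$C_k=\bar C_k\,\epsilon^{-k-1}+O(\epsilon^{-k})$, where
\[
  1+\sum_{k\geq1}\bar C_k\,s^{k+1}
  =\exp\sum_{j\geq1}\frac{h^{2j}s^{2j+1}}{4^j(2j+1)}=e^{\sigma(s)-s},
  \qquad \sigma(s)=\frac2h\operatorname{artanh}\frac{hs}2.
\]
Using \eqref{Eqn: psi} and $(k-1)!=\int_0^\infty s^{k-1}e^{-s}ds$, we find
\[
  -\Res_{v=\infty}\eta_0=[h^{2g}]\sum_{k\geq1}(-1)^{k+1}(k-1)!\,\bar C_k
  =\int_0^\infty[h^{2g}]\,e^{-\sigma(s)}\,\frac{ds}{s^2}.
\]
Change the variable from $s$ to $\sigma$, order by order in $h$. There is no
boundary term at zero, since $\sigma=s+O(s^3)$. As
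$ds/s^2=d\sigma/(\sigma^2\cS(h\sigma)^2)$, the integral equals
\[
  (2g-2)!\,[u^{2g}]\,\cS(u)^{-2}
  =(2g-2)!\,\frac{(1-2g)B_{2g}}{(2g)!}=-\frac{B_{2g}}{2g}=\zeta(1-2g).
  \qedhere
\]
\end{proof}

Together with \eqref{Eqn: sieve} and the Harer--Zagier formula, this completes
the proof of Theorem~\ref{Thm: polynomial}.
\medskip

We close with examples. In genus one, \eqref{Eqn: one point residue} gives
$\chi(\cL_1(a))=(1+(-1)^a)(a^2-4)/96$. Hence
\[
  \chi(\cP_1(a))=-\frac1{12}\quad(a\text{ odd}),\qquad
  \chi(\cP_1(a))=-\frac{a^2}{48}\quad(a\text{ even}).
\]
This can be compared with the Lam\'e equation $U=\frac14(a^2-1)\wp+b$. For odd
$a$ the singularity is always apparent, so $\cP_1(a)$ is an affine bundle over
$\cM_{1,1}$. For $a=2$ the condition is $b=0$. For $a=4$,
Lemma~\ref{Lem: Frobenius} gives $4b^2=3g_2$. The stratum is then the weighted
projective line $\PP(2,6)$ with coordinates $(b,g_3)$, minus the two points where
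the discriminant vanishes. Its Euler characteristic is
$\frac12+\frac16-1=-\frac13$, as the formula predicts.

In genus two, $\chi(\cP_2(a))=\frac1{120}-\chi(\cL_2(a))$, with the following
first values.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|ccccccc}
\toprule
$a$ & $1,\ldots,5$ & $6$ & $7$ & $8$ & $9$ & $10$ & $11$\\
\midrule
$\chi(\cL_2(a))$ & $0$ & $6$ & $7$ & $727/8$ & $84$ & $3199/5$ & $511$\\
\bottomrule
\end{tabular}
\end{center}
These values, and the value $\zeta(-3)=1/120$ at $a=0$, are interpolated for even
and odd $a$, respectively, by
\[
  \frac{(a^2-4)(a^2-16)(37a^4-196a^2+576)}{4423680},\qquad
  \frac{(a^2-1)(a^2-9)(a^2-25)(5a^2-21)}{1474560}.
\]

\end{document}
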